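\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\auth}{\textsc}
\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ub}{\overline u}
\newcommand{\Ical}{\mathcal I}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Periodic solutions to systems of two conservation laws:\\
Non-degenerate flux, global existence, and decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider strictly hyperbolic systems of two conservation laws with periodic initial data, and we establish a Glimm--Lax theorem that does {\sl not} require genuine nonlinearity. If each characteristic speed has at most simple inflections, then data with small variation over a period generate a unique global entropy solution. Its variation stays uniformly small, and it converges uniformly to its mean at the rate $t^{-1/2}$, which is optimal. For a generic flux this covers every state outside a discrete set. For the nonlinear wave equation we allow degeneracies of any finite order, and so every nonlinear analytic stress. The proof has two parts. First, we introduce a functional of wave packets which can grow only when waves of different families cross. Second, we use the nondegeneracy of the flux to count the oscillations that survive for a long time, and we deduce that the total growth is finite.
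\end{abstract}

\section{Introduction}

This paper is devoted to space-periodic solutions of strictly hyperbolic systems of two conservation laws. Suppose that the data have a small variation $\delta$ over one period. The general theory of \auth{Glimm} \cite{Glimm}, \auth{Liu} \cite{Liu}, and \auth{Bianchini and Bressan} \cite{BB} then yields a solution on a time interval of length of order $1/\delta$. It says nothing beyond that time, since each wave keeps crossing the waves of the other family and no interaction potential is available.

For {\sl genuinely nonlinear} systems this difficulty was overcome in 1970 by \auth{Glimm and Lax} \cite{GlimmLax}. They proved that the spreading of rarefactions makes the variation decay like $1/t$, which compensates for the crossings. See also \auth{Dafermos} \cite{Dafermos}, \auth{Bianchini, Colombo, and Monti} \cite{BCM} and, for recent work on uniqueness, \auth{Cheng, Faile, and Krupa} \cite{CFK}.

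Near an inflection of the flux this mechanism is lost. Scalar solutions decay more slowly (\auth{Greenberg and Tong} \cite{GT}), very small oscillations persist for very long times, and shocks split as well as merge. The results known to us in this regime concern scalar equations, data with finite total variation on the whole line (\auth{Liu} \cite{Liu}, \auth{Zumbrun} \cite{Zumbrun}), or systems with a special structure. For elasticity with a hardening stress, \auth{DiPerna} \cite{DiPerna} obtained bounded solutions from invariant regions and compensated compactness; see also \auth{Lin} \cite{Lin} and \auth{Gripenberg} \cite{Gripenberg}. That method gives neither a bound on the variation nor uniqueness, and general systems have no invariant regions. To the best of our knowledge, the global existence of small periodic solutions with bounded variation has remained open, even for the equation $y_{tt}=(y_x-y_x^3)_x$.

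We solve this problem here by means of two ideas of \auth{Glass and LeFloch} \cite{GL}, who studied the Cauchy problem for data with small total variation on the line. The first is to replace genuine nonlinearity by a {\sl nondegeneracy} condition on the successive derivatives of the wave speeds, extending the piecewise genuine nonlinearity of \auth{Iguchi and LeFloch} \cite{IL}. The second is to track {\sl wave packets} with small {\sl inner speed variation}. In \cite{GL} nondegeneracy bounds the number of waves in a Riemann solution. We use it to bound the number of oscillations present at a large time.

Our argument runs as follows. A wave crossing a packet of strength $\omega$ is amplified by a factor $1+O(|\omega|^3)$, and all other interactions are absorbed by a suitable functional. Near a simple inflection the amplitude decays like $t^{-1/2}$. This only gives $\sum|\omega|^3\lesssim\delta/t$, which is not integrable. We gain a power of $t$ by showing that few waves can have a size comparable to the amplitude. The principle that a long-lived oscillation must be wide is known for scalar equations; see the length estimate of \auth{Marconi} \cite{Marconi}. Our backward paths are a discrete relative of the characteristics in \cite{GlimmLax,Dafermos}, and our test functions are the half-plane entropies of \auth{Serre} \cite{Serre} and \auth{Perthame and Tzavaras} \cite{PT}.

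Two limitations should be pointed out. We assume that the variation over a period is small, whereas the genuinely nonlinear theory only needs a small amplitude. Moreover, we do not cover the isolated states at which a generic flux has a degeneracy of order three.

The paper is organized as follows. Section~\ref{S2} states the results. Section~\ref{S3} contains the estimates on wave packets, and Section~\ref{S4} applies them to front tracking approximations. In Section~\ref{S5} we count oscillations, and in Section~\ref{S6} we prove the main theorem.

\section{Periodic solutions of non-degenerate systems}\label{S2}

\subsection{Notation}

We consider the Cauchy problem
\begin{equation}\label{sys}
\del_t u+\del_x f(u)=0,\qquad u(0,x)=u_0(x)=u_0(x+1),\qquad u\in\RR^2 .
\end{equation}
The flux $f$ is smooth near the origin, and $Df$ has eigenvalues $\lam_1<\lam_2$ with eigenvectors $r_1,r_2$. Throughout, $\{i,j\}=\{1,2\}$. We fix {\bf Riemann coordinates} $w_1,w_2$, with $\nabla w_i\cdot r_i>0$ and $\nabla w_j\cdot r_i=0$, and we write $\del_i=\del/\del w_i$.

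Following \cite{GL}, the {\bf critical exponent} $p_i$ is the smallest $k\geq1$ such that $(r_i\cdot\nabla)^k\lam_i\neq0$ at the origin or, equivalently, $\del_i^k\lam_i\neq0$ there. Genuine nonlinearity means $p_i=1$. We work under one of the following assumptions.
\begin{itemize}
\item[(A)] $p_1,p_2\leq2$. In this case we set $p:=2$.
\item[(B)] $p_1=p_2=:p\geq3$, and $\del_i\lam_i(u)=O(|u|^{p-1})$ for $i=1,2$.
\end{itemize}

We denote by $TV$ the variation over one period and by $\ub$ the mean of $u_0$. A periodic function is called an {\bf entropy solution} if, on each square $[n,n+1]\times[x_0,x_0+1]$, it coincides with the vanishing viscosity solution of \cite{BB} issuing from $u(n,\cdot)$, frozen outside a larger interval of fixed length. By finite speed of propagation this makes sense as long as $TV(u(n))$ is small. Such a solution is unique, and it is a weak solution whose shocks satisfy Liu's criterion.

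\subsection{Existence and decay}

\begin{theorem}{\rm (Global periodic solutions.)}\label{main}
Assume {\rm (A)} or {\rm (B)}. There exist $\delta_*,C>0$ with the following property. Let $\delta:=TV(u_0)\leq\delta_*$, and suppose that $|\ub|\leq\delta_*$ in case {\rm (A)} and that $\ub=0$ in case {\rm (B)}. Then \eqref{sys} has a unique entropy solution defined for all $t\geq0$, and
\begin{equation}\label{concl}
TV(u(t))\leq C\delta,\qquad \|u(t)-\ub\|_{L^\infty}\leq C\min\big(\delta,\,t^{-1/p}\big).
\end{equation}
\end{theorem}

In case (A) the constants do not depend on the position of the mean relative to the curves $\del_i\lam_i=0$. By \cite[Section 2.6]{GL}, for a flux in a residual set of the Whitney topology, the states where $\del_i\lam_i=\del_i^2\lam_i=0$ form a submanifold of codimension two. We thus obtain:

\begin{corollary}{\rm (Generic flux.)}
For a generic strictly hyperbolic flux on an open subset of $\RR^2$, Theorem~\ref{main} holds with $p=2$ near every state outside a discrete set.
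\end{corollary}

\begin{corollary}{\rm (Nonlinear wave equation.)}
Let $S$ be smooth near $\overline v$, with $S'(\overline v)>0$ and $S^{(k)}(\overline v)\neq0$ for some $k\geq2$. Consider
$$
y_{tt}=S(y_x)_x \quad\text{on } (0,1/2),\qquad y(t,0)=0,\quad y(t,1/2)=\overline v/2 ,
$$
with initial data such that $y$ satisfies the boundary conditions and $(y_x-\overline v,y_t)$ is small in the $BV$ norm. Then there is a global entropy solution, $(y_x-\overline v,y_t)$ remains small in $BV$, and it tends to zero uniformly at an algebraic rate.
\end{corollary}

\begin{proof}
Extend $y_x$ as an even function and $y_t$ as an odd function, both of period $1$. Then $(y_x-\overline v,y_t)$ has mean zero. In the associated system, $\del_i\lam_i$ is a nonvanishing multiple of $S''(y_x)$. If $k$ is minimal, it follows that (A) holds when $k\leq3$, and that (B) holds with $p=k-1$ otherwise. By uniqueness the solution keeps the symmetry of the data. The Rankine--Hugoniot relation then gives $y_t=0$ at $x=0$ and $x=1/2$.
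\end{proof}

\begin{rema}\rm
The rate $t^{-1/2}$ in case (A) is optimal. Take $f(u)=(u_1^3,\,u_2+u_2^2)$ and define $b>0$ by $(9-6\log2)b^2=1/2$. Let $U$ increase from $b$ to $2b$ on $(0,1/2)$ according to $6(U^2-b^2)U'=U$, and set $U(\xi+1/2)=-U(\xi)$. Then $u_1=t^{-1/2}U(x-3b^2\log t)$, $u_2=0$ is a periodic entropy solution with mean zero.
\end{rema}

From now on, $C$ and $c$ denote positive constants depending only on $f$. All states lie in a small fixed neighborhood of the origin, and we set
$$
g_i:=|\del_i\lam_i(\ub)| .
$$
Thus $g_i=0$ in case (B).

\section{Wave packets and interaction estimates}\label{S3}

\subsection{Notation and preliminaries}

We use the Riemann solver of \cite{BB}, as presented in \cite[Section 3]{GL}. There are smooth maps $\widetilde r_i(u,v,\sigma)$ and $\widetilde\lam_i(u,v,\sigma)$ which reduce to $r_i(u)$ and $\lam_i(u)$ when $v=0$. The {\bf $i$-packet} of length $s$ issuing from $u_-$ is the Lipschitz curve $(u,v,\sigma)(\tau)$, $\tau\in[0,s]$, determined by
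\begin{equation}\label{packet}
u(\tau)=u_-+\int_0^\tau\widetilde r_i,\qquad F(\tau)=\int_0^\tau\widetilde\lam_i,\qquad
v=F-\conv F,\qquad \sigma=(\conv F)'.
\end{equation}
When $s<0$ the concave hull is used. A packet describes a fan of shocks and rarefactions joining $u_-$ to $u_+:=u(s)$, and $\osc\sigma$ is its inner speed variation. Cutting a packet at a zero of $v$ produces two packets. Each Riemann problem is solved by a $1$-packet followed by a $2$-packet, whose lengths are Lipschitz functions of the data.

We need two estimates of \auth{Bianchini} \cite{Bianchini}; see \cite[Theorem 3.1]{GL}.
\begin{itemize}
\item When packets of different families interact, their lengths $s_1,s_2$ change by $O(|s_1s_2|)$.
\item Let two $i$-packets have lengths $s,\widetilde s$ of the same sign. Denote their concatenation by $(\widehat u,\widehat v,\widehat\sigma)$ and its flux by $\widehat F$, and set
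$$
\Ical:=\int_0^{s+\widetilde s}\big(\widehat F-\conv\widehat F-\widehat v\big)\,d\tau\geq0 .
$$
Then the outgoing $i$-packet $(u,v,\sigma)$, of length $s'$, and the outgoing $j$-packet, of length $s''$, satisfy
\begin{equation}\label{Bi}
|s'-s-\widetilde s|+|s''|+\|u-\widehat u\|_{L^\infty}+\|v-\widehat v\|_{L^1}
+\|v\sigma-\widehat v\widehat\sigma\|_{L^1}\leq C\,\Ical ,
\end{equation}
where the norms are taken on the common interval of definition.
\end{itemize}

Set $\rho_i:=\nabla w_i\cdot r_i>0$. Along an $i$-packet, \eqref{packet} gives
\begin{equation}\label{ode}
w_i'=\rho_i(u)+O(v),\qquad w_j'=v\,\beta(u,v,\sigma),\qquad v'=\lam_i(u)-\sigma+O(v),
\end{equation}
with $\beta$ smooth. In particular, $w_i$ is monotone along the packet. We define its {\bf strength}, its {\bf transversal jump}, and its {\bf dissipation} by
$$
\omega:=w_i(u_+)-w_i(u_-),\qquad E:=w_j(u_+)-w_j(u_-),\qquad D:=\int_0^s v\,d\tau\geq0 .
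$$

\subsection{Properties of a single packet}

\begin{lemma}{\rm (Cubic estimates.)}\label{cubic}
For $i$-packets whose end states are at distance $O(a)$ from $\ub$,
\begin{equation}\label{size}
|E|\leq CD,\qquad D\leq C\,(g_i+a^{p-1})\,|\omega|^3 .
\end{equation}
Two such packets with $|\omega|,|\omega'|\leq\ell$ satisfy
\begin{equation}\label{lip}
|E-E'|+|D-D'|\leq C a^{p-2}\big(\ell^3|u_--u_-'|+\ell^2|\omega-\omega'|\big).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{ode}. For the others, set $\tau=s\theta$ with $\theta\in[0,1]$, and write
$$
u=u_-+sU,\qquad v=s^2Y,\qquad \sigma=\lam_i(u_-)+s\Sigma,\qquad F=\lam_i(u_-)\tau+s^2\Phi .
$$
Let $\pi:=\nabla\lam_i\cdot r_i$. Then $\widetilde\lam_i=\lam_i(u)+v\beta_0$ and $\frac{d}{d\tau}\lam_i(u)=\pi(u)+v\beta_1$, with $\beta_0,\beta_1$ smooth in $(u,v,\sigma)$. Hence \eqref{packet} becomes
$$
U'=\widetilde r_i,\qquad \Phi'=\int_0^\theta\big(\pi(u)+s^2Y\beta_1\big)\,d\theta'+sY\beta_0,\qquad
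Y=\Phi-\conv\Phi,\qquad\Sigma=(\conv\Phi)' .
$$
In the region under consideration we have $|\pi|\leq C(g_i+a^{p-1})$ and $|\pi|+|\nabla\pi|\leq Ca^{p-2}$. Recall that $\Phi'\mapsto(\conv\Phi)'$ does not increase distances in the sup norm. Since $s$ is small, we get $\|Y\|+\|\Sigma\|\leq C(g_i+a^{p-1})$, which proves \eqref{size}.

Consider next two packets whose lengths have the same sign. Denote differences by $\Delta$ and set $d:=|\Delta u_-|+|\Delta s|$. The same equations give
$$
\begin{aligned}
\|\Delta U\|&\leq Cd+C\ell\,\|\Delta(U,Y,\Sigma)\|,\\
\|\Delta(Y,\Sigma)\|&\leq Ca^{p-2}\big(d+\ell\|\Delta U\|\big)+C\ell\,\|\Delta(Y,\Sigma)\| .
\end{aligned}
$$
Therefore $\|\Delta U\|\leq Cd$ and $\|\Delta(Y,\Sigma)\|\leq Ca^{p-2}d$. Now $E=s^3\int_0^1Y\beta$ and $D=s^3\int_0^1Y$. Moreover, $\omega/s=\int_0^1\nabla w_i\cdot\widetilde r_i$ is Lipschitz in $(u_-,s)$ and bounded below, so that $|\Delta s|\leq C|\Delta\omega|+C\ell|\Delta u_-|$. This yields \eqref{lip}. If the signs are opposite, we compare both packets with the trivial one.
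\end{proof}

An {\bf entropy pair} $(\eta,q)$ is a solution of $\del_kq=\lam_k\del_k\eta$, $k=1,2$. No convexity is required.

\begin{lemma}{\rm (Entropy production.)}\label{prod}
Let an $i$-packet satisfy $|\sigma-\xi|\leq3\eps$ for some constant $\xi$, and let $|\nabla\eta|\leq N$ along the packet. Then
$$
[q]-\xi[\eta]=-\int_0^s \del_i^2\eta\;\rho_i\,w_i'\;v\,d\tau+O\big(N(D+\eps|\omega|)\big),
$$
and $c\leq\rho_iw_i'\leq C$.
\end{lemma}

\begin{proof}
The left-hand side equals $\int_0^s\sum_k(\lam_k-\xi)\,\del_k\eta\,w_k'\,d\tau$. By \eqref{ode} this is $\int_0^s\del_i\eta\,\rho_i\,v'\,d\tau$, up to the stated error. We integrate by parts, using that $v$ vanishes at both ends. The term containing $\del_1\del_2\eta$ goes into the error, since the entropy equations imply $|\del_1\del_2\eta|\leq C|\nabla\eta|$.
\end{proof}

\subsection{A functional that grows only at crossings}

To each packet we attach the number
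$$
\Upsilon:=|\omega|-K_0D ,
$$
and we add these numbers over families of packets. The constant $K_0$ is fixed below. We then shrink the neighborhood of the origin so that $|\omega|/2\leq\Upsilon\leq|\omega|$. Cutting a packet does not change $\Upsilon$.

\begin{proposition}{\rm (Interaction estimates.)}\label{inter}
Replace two adjacent packets by the solution of the Riemann problem joining their extreme states. If $K_0$ is large, the following holds.

1. If the packets belong to the same family, $\Upsilon$ does not increase.

2. If a $2$-packet $\omega_2$ crosses a $1$-packet $\omega_1$, at distance $O(a)$ from $\ub$, then $\Upsilon$ increases by at most
$Ca^{p-2}\big(|\omega_1|^3|\omega_2|+|\omega_1||\omega_2|^3\big)$.
\end{proposition}

\begin{proof}
1. Let $\omega,\widetilde\omega$ be the incoming strengths. Let $\ell$ be the larger and $\ell_0$ the smaller of their absolute values.

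Suppose first that the signs are opposite. By \eqref{size} and \eqref{lip}, the packet of strength $\omega+\widetilde\omega$ issuing from the left state misses the right state by $O(\ell^2\ell_0)$, and its dissipation is $D+\widetilde D+O(\ell^2\ell_0)$. Hence $\Upsilon$ changes by at most $-2\ell_0+C(1+K_0)\ell^2\ell_0\leq0$.

Suppose next that the signs agree. Recall that $\widetilde\lam_i=\lam_i(u)+v\beta_0$, and note that $|v||\sigma-\widehat\sigma|\leq|v\sigma-\widehat v\widehat\sigma|+C|v-\widehat v|$. So \eqref{Bi} implies $\|F-\widehat F\|_{L^\infty}\leq C\Ical$. The two intervals of definition have length $O(\ell)$ and differ by $O(\Ical)$. The outgoing $i$-packet therefore has dissipation
$$
\int_0^{s'}(F-\conv F)=\int_0^{s+\widetilde s}(\widehat F-\conv\widehat F)+O(\ell\Ical)
\geq D+\widetilde D+\Ical/2 .
$$
The outgoing $j$-packet has strength $O(\Ical)$ and nonnegative dissipation. Since the total jump of $w_i$ is unchanged, the outgoing $i$-packet has strength $\omega+\widetilde\omega+O(\Ical)$. Thus $\Upsilon$ changes by at most $C\Ical-K_0\Ical/2$, which is nonpositive for large $K_0$.

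2. Let primes denote outgoing quantities. We have $|\omega_i'|\leq C|\omega_i|$, and the left state of the $j$-packet moves by $O(|\omega_i|)$. Equating the total jumps of $w_i$ gives $\omega_i'-\omega_i=E_j-E_j'$. By \eqref{lip},
$$
|\omega_i'-\omega_i|+|D_j'-D_j|\leq Ca^{p-2}\big(|\omega_j|^3|\omega_i|+\omega_j^2\,|\omega_j'-\omega_j|\big).
$$
We add these inequalities for $i=1,2$ and absorb the last terms.
\end{proof}

\section{Front tracking approximations}\label{S4}

\subsection{The periodic scheme}

Fix disjoint compact intervals $J_1,J_2$ such that $J_i$ contains all $i$-speeds in its interior. An {\bf $i$-curve} is a polygonal line $x=\gamma(t)$ with slopes in $J_i$. A {\bf window} is a time interval $[n,n+1]$, where $n$ is an integer.

We start from piecewise constant periodic data with mean $\ub$ and variation at most $\delta$, which converge to $u_0$ in $L^1_{loc}$ as $\eps\to0$. In each window we run the algorithm of \cite[Section 5]{GL} on the circle $\RR/\mathbb Z$. At integer times we restart it, solving all jumps exactly.

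The rules of the algorithm are local. Hence, over a period and during a window, the lifted solution coincides with one produced on the line from data truncated to a fixed number of periods. (Simultaneous interactions at distinct points are treated one after the other.) If the variation at time $n$ is $O(\delta)$, the results of \cite[Section 5]{GL} therefore provide a periodic, piecewise constant function $u^\eps$ on the window, with the following properties.

\begin{itemize}
\item[(P1)] There are finitely many fronts per period. They are segments, whose end points we call {\bf vertices}. An {\bf $i$-front} carries an $i$-packet such that $\sigma$ differs from the slope of the front by at most $3\eps$. The remaining fronts are {\bf artificial}, and have a fixed slope to the right of $J_2$.

\item[(P2)] Inside the window, exactly two fronts meet at a vertex, with extreme states $u_l,u_r$. If neither is artificial, the outgoing fronts are obtained by cutting the packets of a Riemann solution joining $u_l$ to a state $\widetilde u_r$. Either $\widetilde u_r=u_r$, or a new artificial front joins $\widetilde u_r$ to $u_r$. If an artificial front overtakes a packet, this packet is issued again from $u_l$ with the same length, is possibly cut, and is followed by the artificial front.

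\item[(P3)] Glimm's estimates hold. The variation per period is at most $C\delta$. So is the sum, over the vertices of one period, of the increases in the total strength of either family. The $j$-fronts that meet a given $i$-curve, possibly at their end points, have total strength at most $C\delta$.

\item[(P4)] At each time the artificial fronts have total strength at most $\eps$ per period.
\end{itemize}

An artificial wave crosses packets of total strength $O(\delta)$ during a window, and each crossing multiplies its size by $1+O(|\omega|)$. By (P4), the maximal sizes of these waves thus add up to $O(\eps)$ per period.

We fix a final time $T$, and write $o(1)$ for quantities that tend to zero with $\eps$ when $T$ and $\delta$ are fixed. By (P1) and (P4), the mean of $u^\eps$ is $\ub+o(1)$. Set
$$
a_i(t):=\|w_i(u^\eps(t))-w_i(\ub)\|_{L^\infty},\qquad a(t):=\max\big(a_1(t),a_2(t)\big).
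$$
Then $a\leq C\delta$. Expanding $w_i$ at $\ub$ and averaging, we also find
\begin{equation}\label{mean}
a_i(t)\leq\osc w_i(u^\eps(t))+Ca(t)^2+o(1).
\end{equation}

\subsection{Growth of the variation}

Let $\Upsilon(n)$ be the sum of $\Upsilon$ over one period just after the restart at time $n$. It is comparable to $TV(u^\eps(n))$. Consider a $j$-curve in the window $[n,n+1]$ that avoids the vertices and has finitely many points on the fronts, and form the sum $\sum|\omega|^3$ over the $i$-fronts it crosses. We denote by $y_n$ the supremum of these sums over all such curves and both values of $j$.

\begin{lemma}{\rm (Growth over a window.)}\label{growth}
If $a$ denotes the supremum of $a(t)$ over the window, then
$$
\Upsilon(n+1)\leq\Upsilon(n)+C\delta\,a^{p-2}\,y_n+C\eps .
$$
\end{lemma}

\begin{proof}
The value of $\Upsilon$ on a Riemann solution is a Lipschitz function of its end states. Hence the creation of artificial fronts, their crossings, and the restart contribute $O(\eps)$ altogether. By Proposition~\ref{inter}, it remains to prove that
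\begin{equation}\label{cross}
\sum|\omega_\alpha|^3|\omega_\beta|\leq C\delta\,y_n ,
\end{equation}
where the sum is over the vertices of one period at which an $i$-front $\alpha$ meets a $j$-front $\beta$.

For a $j$-front $\beta$, consider the chains of consecutive $j$-fronts that start with $\beta$ and stay in the window. Let $A_\beta$ be the maximum, over these chains, of the sum of $|\omega_\alpha|^3$ over the incoming $i$-fronts met by the chain. Shifting a chain slightly toward the side from which the $i$-fronts arrive, we see that $A_\beta\leq y_n$.

The quantity $\sum_\beta|\omega_\beta|A_\beta$, summed over the $j$-fronts of one period at time $t$, changes only at vertices. There, every incoming value of $A$ is at least as large as every outgoing one, and it is larger by $|\omega_\alpha|^3$ at a crossing. So this quantity increases by at most $y_n$ times the increase in the $j$-strength, minus $|\omega_\alpha|^3|\omega_\beta|$ at a crossing. It is nonnegative, and initially at most $C\delta y_n$. Now \eqref{cross} follows from (P3).
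\end{proof}

\section{Counting the oscillations}\label{S5}

In this section we consider a union of consecutive windows $[n_1,n_2]$ on which (P1)--(P4) hold. We denote by $a_i$ and $a$ the suprema of $a_i(t)$ and $a(t)$ over this interval, and we set
\begin{equation}\label{R}
R_j:=\delta\,(n_2-n_1)\,(g_j+a^{p-1})\,a_j^2 .
\end{equation}
By \eqref{size} and (P3),
\begin{equation}\label{trace}
\int_{n_1}^{n_2}\sum_{j\text{-fronts}}D\,dt\leq CR_j,\qquad
\sum_{j\text{-fronts meeting }\gamma}D\leq CR_j .
\end{equation}
Here the first sum is over one period, and $\gamma$ is any $i$-curve.

\subsection{Backward paths}

A {\bf path} is an $i$-curve along which a value of $u^\eps$ has been selected. Where the curve runs along a front, one of the two sides is specified.

\begin{lemma}{\rm (Persistence of extreme values.)}\label{paths}
From each point $P$ off the fronts one can draw, backward to the time $n_1$, an {\bf upper path} and a {\bf lower path} along which, respectively,
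$$
w_i\geq w_i(P)-CR_j-o(1),\qquad w_i\leq w_i(P)+CR_j+o(1).
$$
In particular,
\begin{equation}\label{maxp}
a_i\leq a_i(n_1)+CR_j+o(1).
\end{equation}
If all values of $w_i$ on an upper path exceed all values on a lower path, the two paths do not cross.
\end{lemma}

\begin{proof}
We move backward with a fixed slope in $J_i$, crossing $j$-fronts and artificial fronts. If we hit an $i$-front, we follow it backward on the side from which we came.

Suppose that we reach a vertex. Our state then belongs to the outgoing $i$-fan, which may be trivial. Let $u^L$ and $u^R$ be the states immediately to the left and to the right of the incoming $i$-fronts. If there is no such front, both are the state found in the backward directions with slopes in $J_i$. At the time $n_1$ we take the two values of $u^\eps(n_1)$ on either side of the vertex.

In all cases, $u^L$ is linked to the left end of the outgoing $i$-fan by $j$-fronts and artificial fronts that meet the vertex, and $u^R$ is linked in the same way to the right end. Recall that $w_i$ is monotone along the fan. If it increases from left to right, the upper path continues with $u^R$ and the lower path with $u^L$. Otherwise we make the opposite choice.

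Along an upper path traced backward, $w_i$ can thus decrease only by the jumps $E$ of the $j$-fronts that meet the path, and by the jumps across artificial fronts. By \eqref{size}, \eqref{trace}, and (P4), these add up to at most $CR_j+o(1)$. The lower path is treated in the same way, and \eqref{maxp} follows.

Finally, two paths as in the last statement never share a state. They can touch only on the two sides of an $i$-front, where each stays on its own side, or at a vertex. At a vertex they arrive in different states of the same monotone fan, and our rule preserves their order.
\end{proof}

\subsection{The counting estimate}

The nondegeneracy of the flux enters through the following result. The small constant $c_0$ and the large constant $C_1$ depend only on $f$.

\begin{proposition}{\rm (Number of oscillations.)}\label{count}
Let $[n_1,n_2]=[n-\tau,n+1]$ with $\tau\geq1$, and suppose that
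$$
0<h\leq M\leq c_0,\qquad a_i\leq M,\qquad R_j\leq c_0h .
$$
Let $P_0,\ldots,P_k$ be points of the window $[n,n+1]$, off the fronts, ordered either along a $j$-curve or along one period of a line $t=$ const. Assume that $w_i$ is alternately $\leq\alpha_0$ and $\geq\alpha_0+h$ at these points, for some $\alpha_0$. Then, if $\eps$ is small in terms of $h,\delta,T$,
\begin{equation}\label{cnt}
k\,\Lambda\,h^2\,\tau\leq CM^2
\end{equation}
holds with $\Lambda=h^p$. If $g_i\geq C_1a$, it also holds with $\Lambda=g_ih$.
\end{proposition}

\begin{proof}
We may assume $k\geq1$. Write $w=w_i$, $z=w_j$, $\lam=\lam_i$, and let $(\overline w,\overline z)$ be the coordinates of $\ub$. For a given entropy pair, we denote by $\Pi=[q]-\dot x[\eta]$ the production at a front with slope $\dot x$.

{\sl Step 1. A family of entropies.} For each $\alpha$, let $\Theta_\alpha=(\eta_\alpha,q_\alpha)$ be the entropy pair such that
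$$
\eta_\alpha=1\ \text{ on } z=\overline z,\qquad q_\alpha=\lam\,\eta_\alpha\ \text{ on } w=\alpha .
$$
The second condition is a linear differential equation for $\eta_\alpha$ along $w=\alpha$. This is therefore a Goursat problem, whose solution is smooth in all variables, with $\eta_\alpha$ close to $1$. Along $z=\overline z$ we have $\del_wq_\alpha=\lam\,\del_w\eta_\alpha=0$, so $\Theta_\alpha=(1,\lam(\alpha,\overline z))$ there. Consequently,
\begin{equation}\label{ND}
\del_\alpha^r\Theta_\alpha(w,z)=\big(0,\del_w^r\lam(\alpha,\overline z)\big)+O(|z-\overline z|),\qquad 1\leq r\leq p .
\end{equation}
Moreover, for any smooth function $\theta$ and any $w_*$,
\begin{equation}\label{pair}
(\eta,q)(w,z):=\int_{w_*}^w\theta(\alpha)\,\Theta_\alpha(w,z)\,d\alpha
\end{equation}
is an entropy pair, because $q_\alpha=\lam\eta_\alpha$ at $\alpha=w$.

{\sl Step 2. Dissipation of the $i$-family.} Take $w_*=\overline w$ and $\theta(\alpha)=\alpha-\overline w$. Along all packets we have $|w-\overline w|\leq CM$; for $j$-packets this follows from \eqref{ode} and \eqref{trace}. In this range,
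$$
|\eta|+|\del_z^2\eta|\leq CM^2,\qquad|\nabla\eta|\leq CM,\qquad\del_w^2\eta\geq c .
$$
Over one period, $\frac{d}{dt}\int\eta(u^\eps)\,dx=\sum\Pi$. Let $\mathcal D$ be the integral over $[n-\tau,n]$ of the sum of $D$ over the $i$-fronts of one period. Lemma~\ref{prod} and \eqref{trace} give
$$
(c-CM)\,\mathcal D\leq CM^2+CMR_j+o(1),
$$
and hence $\mathcal D\leq CM^2$.

{\sl Step 3. The paths.} Draw an upper path from each high point $P_l$ and a lower path from each low point, and call them $\gamma_l$. If $c_0$ is small, then $w\geq\alpha_0+2h/3$ on the upper paths and $w\leq\alpha_0+h/3$ on the lower ones. Since $J_1$ and $J_2$ are disjoint, two consecutive paths are ordered at the earlier of their starting times, and this order is the same for all $l$. By Lemma~\ref{paths} it persists at all earlier times.

At time $n$ the paths lie in an interval of length $C$. No upper path crosses an integer translate of a lower path. Therefore, at each time in $[n-\tau,n]$, all paths lie in an interval of length $C+2$.

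{\sl Step 4. Flux across the paths.} Let $\varphi\geq0$ be a bump function of integral $1$ supported in $(\alpha_0+h/3,\alpha_0+2h/3)$, obtained by rescaling a fixed one. In \eqref{pair} take $w_*=\alpha_0$ and $\theta=h^r\varphi^{(r)}$, where $r=p_i$ if $\Lambda=h^p$, and $r=1$ if $\Lambda=g_ih$. Then
$$
|\eta|+|\del_z^2\eta|\leq C,\qquad|\nabla\eta|\leq Ch^{-1},\qquad|\del_w^2\eta|\leq Ch^{-2}.
$$
The pair vanishes on the lower paths. On an upper path, an integration by parts and \eqref{ND} give
$$
q-\dot\gamma_l\,\eta=(-h)^r\Big(\int\varphi(\alpha)\,\del_w^r\lam(\alpha,\overline z)\,d\alpha+O(a)\Big).
$$
If $r=p_i$, then $|\del_w^r\lam|\geq c$, while $a\leq C\delta$ and $h^r\geq h^p$. If $r=1$ and $g_i\geq C_1a$, then $|\del_w\lam|=g_i+O(a)$ on the support of $\varphi$. In both cases $q-\dot\gamma_l\eta$ has a constant sign and modulus at least $c\Lambda$.

We apply Green's formula on $[n-\tau,n]$ to each of the $k$ regions between consecutive paths, and add the results. By Step 3,
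$$
c\,k\,\Lambda\,\tau\leq C\sup|\eta|+C\int_{n-\tau}^n\sum|\Pi|\,dt ,
$$
where the sum is over one period. By Lemma~\ref{prod}, \eqref{trace}, and Step 2, the right-hand side is at most
$$
C\big(1+h^{-2}\mathcal D+h^{-1}R_j\big)+o(1)\leq CM^2h^{-2}.
$$
This proves \eqref{cnt}.
\end{proof}

\section{Proof of the existence theorem}\label{S6}

We may assume $\delta>0$. Define the expected sizes of the solution and of its two components by
\begin{equation}\label{mu}
m(t):=(1+t)^{-1/p},\qquad \big(g_i+m(t)^{p-1}\big)\,\mu_i(t)^2=m(t)^{p+1}.
\end{equation}
In case (B) we have $\mu_i=m$. In both cases $\mu_i$ is decreasing, $c\,m^{3/2}\leq\mu_i\leq m$, and $\mu_i(t/4)\leq C\mu_i(t)$.

We will choose a large constant $K$, then $\delta_*$ small in terms of $K$, and finally $\eps$ small in terms of $K,\delta,T$. Constants $C_K$ may depend on $K$, while $C$ and $c$ do not. We prove by induction on the integer $n\leq T$ that
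\begin{equation}\label{ind}
\Upsilon(n)\leq\Upsilon(0)+\delta,\qquad a_i(n)\leq K\mu_i(n)\quad(i=1,2).
\end{equation}
This holds for $n=0$, since $a\leq C\delta$. Assume that it holds up to the time $n<T$. Then $u^\eps$ is defined on $[0,n+1]$ and satisfies (P1)--(P4) there.

\subsubsection*{Step 1. Bounds inside the windows.}
Let $l\leq n$, and let $A_i\leq C\delta$ be the supremum of $a_i(t)$ on $[l,l+1]$. By \eqref{maxp},
$$
A_i\leq K\mu_i(l)+C\delta A_j^2+o(1).
$$
Adding the two inequalities gives $A_1+A_2\leq5Km(l)$. Inserting this bound and using $\mu_i\geq c\,m^{3/2}$, we get $A_i\leq2K\mu_i(l)$.

Write now $m=m(n+1)$ and $\mu_i=\mu_i(n+1)$. On any interval $[n-\tau,n+1]$ with $1\leq\tau\leq n/2$, it follows from \eqref{R} and \eqref{mu} that
\begin{equation}\label{src}
a_i\leq CK\mu_i,\qquad a\leq CKm,\qquad R_j\leq C_K\,\delta\,\tau\,m^{p+1}.
\end{equation}

\subsubsection*{Step 2. Decay of the amplitude.}
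Suppose, by contradiction, that $a_i(n+1)>K\mu_i$. Then $K\mu_i\leq C\delta$, so that $m\leq C\delta^{2/3}$ and $n$ is large. By \eqref{mean} and \eqref{src}, the oscillation of $w_i$ at time $n+1$ is at least $K\mu_i-CK^2m^2-o(1)\geq K\mu_i/2$. We apply Proposition~\ref{count} with $k=1$ and
$$
h=K\mu_i/2,\qquad M=CK\mu_i\leq C\delta,\qquad
\tau=\Big\lfloor\frac{n\mu_i}{2m}\Big\rfloor .
$$
Note that $\tau\geq c\,\mu_i\,m^{-p-1}\geq1$, and that $R_j\leq C_K\delta\mu_i\leq c_0h$ by \eqref{src}. We obtain $\Lambda\tau\leq C$. Let $C_2$ be such that $C_1a\leq C_2Km$, and distinguish between two cases.
\begin{itemize}
\item If $g_i\geq C_2Km$, then we are in case (A) and we may take $\Lambda=g_ih$. By \eqref{mu}, $\Lambda\tau\geq cKg_i\mu_i^2m^{-3}\geq cK$.
\item If $g_i<C_2Km$, then $\mu_i\geq cK^{-1/2}m$; in case (B) this is trivial. We take $\Lambda=h^p$ and find $\Lambda\tau\geq cK^p(\mu_i/m)^{p+1}\geq cK^{(p-1)/2}$.
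\end{itemize}
Both are impossible if $K$ is large. This fixes $K$ and proves the second inequality in \eqref{ind} at time $n+1$.

\subsubsection*{Step 3. Summability of the crossings.}
For $n\leq\delta^{-p}$ we use (P3) and the bound $a\leq C\delta$, which give
\begin{equation}\label{early}
a^{p-2}\,y_n\leq C\delta^{p+1}.
\end{equation}
For $n>\delta^{-p}$ we have $m\leq\delta$, and we set
$$
\kappa:=(m/\delta)^{1/(p+6)}\leq1,\qquad h=\kappa m,\qquad M=CKm,\qquad\tau=\lfloor\kappa n/2\rfloor\geq1 .
$$
By \eqref{src}, $R_j\leq C_K\delta\kappa m\leq c_0h$ for $j=1,2$. So Proposition~\ref{count} applies to both families.

Take a $j$-curve as in the definition of $y_n$, and call an $i$-front {\bf large} if $|\omega|\geq2h$. The jump of $w_i$ across a large front spans an interval $[lh,(l+1)h]$ with $l\in\mathbb Z$, and only $C_K\kappa^{-1}$ such intervals can occur. Suppose that the curve crosses $k$ fronts spanning the same interval. Then it contains $k+1$ alternating points, and \eqref{cnt} gives
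$$
k\leq\frac{CM^2}{h^{p+2}\,\tau}\leq C_K\,\kappa^{-p-3}.
$$
Hence the curve crosses at most $C_K\kappa^{-p-4}$ large fronts, each of strength at most $CKm$. By (P3), the other fronts contribute at most $C\delta h^2$ to $\sum|\omega|^3$. Therefore
$$
y_n\leq C_K\big(\kappa^{-p-4}m^3+\delta\kappa^2m^2\big)=2C_K\,\delta\,\kappa^2m^2 .
$$
With $\nu:=2/(p(p+6))$, we conclude that
\begin{equation}\label{late}
a^{p-2}\,y_n\leq C_K\,\delta\,n^{-1}\,(n\delta^p)^{-\nu}.
\end{equation}

The bounds \eqref{early} and \eqref{late} hold in the earlier windows as well, and their sum over all windows is at most $C_K\delta$. By Lemma~\ref{growth},
$$
\Upsilon(n+1)\leq\Upsilon(0)+C_K\delta^2+C\eps T\leq\Upsilon(0)+\delta .
$$
This completes the induction.

\subsubsection*{Step 4. Convergence.}
By \eqref{ind}, (P3), and Step 1, the function $u^\eps$ satisfies \eqref{concl} on $[0,T]$, with a constant independent of $T$, $\eps$, and $\delta$. By Helly's theorem, a subsequence converges in $L^1_{loc}$ at every time, and the limit $u$ satisfies \eqref{concl} as well.

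By (P1) and (P4), the rate at which $u^\eps$ departs in $L^1$ from the exact solutions of the Riemann problems at its jumps is $O(\eps)$ per period. The semigroup of \cite{BB} is Lipschitz continuous, so the standard error formula \cite[Theorem 2.9]{Bressan} applies in each window. It shows that $u$ is the entropy solution on $[0,T]$. Since $T$ is arbitrary and the entropy solution is unique, the proof of Theorem~\ref{main} is complete. \qed

\end{document}
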